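\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\newcommand\one{\mathbf 1}
\newcommand\cH{\mathcal H}
\newcommand\cR{\mathcal R}
\newcommand\cN{\mathcal N}
\newcommand\cV{\mathcal V}
\newcommand\BMO{\mathrm{BMO}}
\newcommand\diam{\operatorname{diam}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title[Singular integrals and Hardy spaces $H^1$]{Singular integral characterizations\\ of Hardy spaces $H^1$\\ on spaces of homogeneous type\\ and the failure of the Riesz transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hardy space $H^1$ of every infinite space of homogeneous type is characterized by a single Calder\'on--Zygmund operator. This gives an F. and M. Riesz theorem and a Fefferman--Stein decomposition of BMO in the full Coifman--Weiss setting. We also show that the Riesz transform need not characterize $H^1$, even on a surface of bounded geometry whose heat kernel satisfies the same two-sided and gradient bounds as that of the plane.
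\end{abstract}

\maketitle

\section{Introduction and statement of the results}

The space $H^1(\R^n)$ was first defined through conjugate functions \cite{SW}. In the form given by Fefferman and Stein \cite{FS}, an integrable function $f$ belongs to it exactly when its Riesz transform $\cR f$ is integrable, and
\begin{equation}\label{riesz}
C^{-1}\|f\|_{H^1}\le \|f\|_1+\|\cR f\|_1\le C\|f\|_{H^1}.
\end{equation}
Atoms, maximal functions and the duality with BMO were later carried over to spaces of homogeneous type \cite{CW,MS,U1}. Characterizations by singular integrals have remained tied to additional structure. They are known for local fields and regular martingales \cite{CT,J}, for homogeneous Fourier multipliers \cite{U2}, and for homogeneous groups \cite{CG}.

Dziuba\'nski \cite{D} proved \eqref{riesz} for the Dunkl operators of the group $\Z_2^n$ and for multidimensional Bessel operators. In both cases $H^1$ is the Coifman--Weiss space of a doubling measure which is not translation invariant. General reflection groups, other systems of Dunkl multipliers, and classes of potentials were treated in \cite{ADH}, \cite{DH} and \cite{H}, respectively. This line of work raises two questions.
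\begin{itemize}
\item Is every Coifman--Weiss space $H^1$ characterized by finitely many singular integrals?
\item If the space carries a Laplacian with two-sided Gaussian heat kernel bounds, does its Riesz transform characterize $H^1$?
\end{itemize}
To the best of our knowledge both were open. For manifolds with such bounds, Russ \cite{R} proved the second inequality in \eqref{riesz}. For local Hardy spaces and for nondoubling manifolds see \cite{MV} and \cite{MMV}. We answer the first question positively, with one operator, and the second negatively.

Let $(X,d)$ be a metric space with infinitely many points, and let $\mu$ be a Borel measure such that $V(x,r)=\mu(B(x,r))$ satisfies $0<V(x,2r)\le CV(x,r)<\infty$. An atom is a function $a$ supported in a ball $B$, with $|a|\le\mu(B)^{-1}$ and $\int a\,d\mu=0$. The space $H^1$ consists of the sums $\sum c_ia_i$ of atoms with $\sum|c_i|<\infty$, and the norm is the infimum of $\sum|c_i|$. Its dual is BMO modulo constants. When $\mu(X)<\infty$, the elements of $L^1$ and $L^2$ and the complex measures in Theorem \ref{thmA} are understood to have integral zero.

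We assume that for some $A>1$
\begin{equation}\label{gap}
B(x,Ar)\ne B(x,r)\quad\text{whenever}\quad B(x,r)\ne\{x\}\ \text{ and }\ B(x,Ar)\ne X.
\end{equation}
This holds for connected spaces and for connected graphs. In general it is only a normalization. Indeed, on any space of homogeneous type one may pass to the measure distance, and then to a metric equivalent to a power of it, without changing $H^1$ \cite{CW,MS}. A ball of the measure distance which is neither a point nor the whole space has measure comparable to its radius, and \eqref{gap} follows.

A Calder\'on--Zygmund operator is a bounded operator on $L^2$ whose kernel off the diagonal satisfies, for some $\eta>0$,
\begin{equation}\label{CZ}
|K(x,y)|\le \frac{C}{V(x,d(x,y))},\qquad
|K(x,y)-K(x,y')|\le \frac{C\,(d(y,y')/d(x,y))^\eta}{V(x,d(x,y))}
\end{equation}
when $d(y,y')\le d(x,y)/2$, together with the same bounds for $K(y,x)$. Such an operator maps $H^1$ into $L^1$ \cite{CW}. For a real antisymmetric operator $\cH$ and complex measures $\sigma,\tau$ we write $\cH\sigma=\tau$ if $\int\varphi\,d\tau=-\int\cH\varphi\,d\sigma$ for every $\varphi\in L^2$ such that $\varphi$ and $\cH\varphi$ are bounded and continuous.

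\begin{theorem}\label{thmA}
On every space $(X,d,\mu)$ as above there is a real Calder\'on--Zygmund operator $\cH$, with $\cH^*=-\cH$ and $\cH^2=-I$, which has the following properties.

\textup{(a)} A function $f\in L^1$ belongs to $H^1$ if and only if $\cH f\in L^1$, and
\begin{equation}\label{main}
C^{-1}\|f\|_{H^1}\le\|f\|_1+\|\cH f\|_1\le C\|f\|_{H^1}.
\end{equation}

\textup{(b)} If $\sigma$ and $\cH\sigma$ are complex measures, then both are absolutely continuous, with densities in $H^1$.

\textup{(c)} $\BMO=L^\infty+\cH L^\infty$.

\noindent The constants depend only on $A$ and on the doubling constant.
\end{theorem}

The theorem says something even for Lebesgue measure on $\R^n$, $n\ge3$, where no single smooth homogeneous multiplier $m$ satisfies \eqref{main}. By \cite{J} one would need $m(\xi)\ne m(-\xi)$ on the whole sphere, and the Borsuk--Ulam theorem forbids this.

The operator $\cH$ is constructed and depends on choices. Our second result shows that the canonical candidate cannot replace it. On a Riemannian manifold let $\mu$ be the volume, $\Delta\ge0$ the Laplace--Beltrami operator, $h_t$ the kernel of $e^{-t\Delta}$, and $\cR=\nabla\Delta^{-1/2}$.

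\begin{theorem}\label{thmB}
There is a complete connected Riemannian surface $M$ of bounded geometry with the following properties.

\textup{(a)} $V(p,r)\asymp r^2$ for all $p\in M$ and $r>0$, and every ball $B$ of radius $r$ satisfies
\begin{equation}\label{poincare}
\int_B|u-u_B|\,d\mu\le Cr\int_B|\nabla u|\,d\mu .
\end{equation}

\textup{(b)} For all $t>0$ and $p,q\in M$,
\begin{equation}\label{heat}
h_t(p,q)\ge\frac ct\,e^{-Cd(p,q)^2/t},\qquad
h_t(p,q)+\sqrt t\,|\nabla_ph_t(p,q)|\le\frac Ct\,e^{-cd(p,q)^2/t}.
\end{equation}
The operator $\cR$ is bounded on $L^s$ for $1<s<\infty$, of weak type $(1,1)$, and bounded from $H^1$ to $L^1$.

\textup{(c)} There is $f\in L^1\setminus H^1$ with $\cR f\in L^1$. The first inequality in \eqref{riesz} fails even on $H^1\cap L^2$, and $\BMO\ne L^\infty+\cR^*L^\infty$.
\end{theorem}

On $M$ the atomic space $H^1$ is also the space defined by the heat maximal function \cite{DP}, so the failure does not depend on the choice between these definitions.

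Several ingredients come from earlier work. The operator $\cH$ rotates pairs of Auscher--Hyt\"onen wavelets \cite{AH}, as the dyadic Hilbert transform of \cite{DPe} rotates pairs of Haar functions. The proof in \cite{D} passes from a matrix inequality to the subharmonicity of a power $|F|^q$, $q<1$. We use instead the defect in the triangle inequality, summed over all scales and combined with a maximal function, in the spirit of Bourgain's argument for analytic martingales \cite{B}. The surface $M$ is modelled on the spaces of Laakso \cite{L}. Riesz products were used to disprove conjugate function characterizations in \cite{GGT,J}. What makes them available here is that on $M$ a real function can be almost equal to its own Riesz transform. This comes from the sharpness of Hilbert's inequality.

Sections \ref{secW}--\ref{secA} prove Theorem \ref{thmA}. Sections \ref{secM}--\ref{secB} prove Theorem \ref{thmB}(c). Parts (a) and (b) of that theorem are verified in the appendix.

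\section{Splines and wavelets}\label{secW}

We need the following results of Auscher and Hyt\"onen \cite{AH}, which hold on every doubling metric measure space. There are a small $\delta>0$, an exponent $\eta\in(0,1]$, and sets $X_k\subset X_{k+1}$, $k\in\Z$, such that $X_k$ is $\delta^k$-separated and $d(x,X_k)<2\delta^k$ for all $x$. There are splines $s^k_\alpha$, $\alpha\in X_k$, with
\begin{equation}\label{spl}
0\le s^k_\alpha\le\one_{B(\alpha,C\delta^k)},\qquad
\sum_{\alpha\in X_k}s^k_\alpha=1,\qquad
|s^k_\alpha(x)-s^k_\alpha(y)|\le C\Big(\frac{d(x,y)}{\delta^k}\Big)^\eta .
\end{equation}
Their closed spans $\cV_k$ in $L^2$ increase with $k$, and
\begin{equation}\label{interp}
g=\sum_{\beta\in X_k}g(\beta)\,s^k_\beta\qquad\text{for } g\in\cV_k .
\end{equation}
The orthogonal projection $\Pi_k$ onto $\cV_k$ has a continuous symmetric kernel with
\begin{equation}\label{proj}
|\Pi_k(x,y)|\le C\,V(x,\delta^k)^{-1}e^{-cd(x,y)/\delta^k}.
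\end{equation}

Let $\Lambda$ be the set of indices $\lambda=(k,x_\lambda)$ with $x_\lambda\in X_{k+1}\setminus X_k$. We call $k$ the level of $\lambda$, and put $B_\lambda=B(x_\lambda,\delta^k)$ and $V_\lambda=\mu(B_\lambda)$. There are real wavelets $\psi_\lambda$ of integral zero such that those of level $k$ form an orthonormal basis of $\cV_{k+1}\ominus\cV_k$, and
\begin{equation}\label{wav}
|\psi_\lambda(x)|+\frac{|\psi_\lambda(x)-\psi_\lambda(y)|}{(d(x,y)/\delta^k)^\eta}
\le C\,V_\lambda^{-1/2}e^{-cd(x,x_\lambda)/\delta^k}
\quad\text{if } 0<d(x,y)\le\delta^k .
\end{equation}
Together they form a basis of $L^2$, or of its mean zero subspace if $\mu(X)<\infty$.

For a complex measure $F$ of total variation $\|F\|$ set
\[
F_\lambda=\int\psi_\lambda\,dF,\qquad
SF=\Big(\sum_\lambda|F_\lambda|^2\,V_\lambda^{-1}\one_{B_\lambda}\Big)^{1/2},\qquad
\cN F(x)=\sup_\varphi\Big|\int\varphi\,dF\Big| .
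\]
The supremum is over all $\varphi$ which, for some $r>0$, vanish outside $B(x,r)$ and satisfy $|\varphi|\le V(x,r)^{-1}$ and $|\varphi(y)-\varphi(z)|\le V(x,r)^{-1}(d(y,z)/r)^\eta$.

By \eqref{wav}, $V_\lambda^{-1/2}\psi_\lambda$ is a bounded multiple of a molecule. So if $\sum V_\lambda^{1/2}|g_\lambda|<\infty$, the series $g=\sum g_\lambda\psi_\lambda$ converges in $H^1$. For such $g$,
\begin{equation}\label{norms}
\|\cN g\|_1\le C\|g\|_{H^1}\le C'\|Sg\|_1\le C'\sum_\lambda V_\lambda^{1/2}|g_\lambda| .
\end{equation}
The first inequality is checked on atoms, and the last is trivial. The middle one is the usual wavelet estimate for $H^1$ (see \cite{FY}). It is dual to the Carleson condition for the wavelet coefficients of BMO functions proved in \cite[Section 11]{AH}.

\section{Key lemma}

Two real linear combinations of complex numbers cannot be large and perpendicular if all the numbers point in nearly the same direction. We need this in a quadratic form.

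\begin{lemma}\label{key}
Let $m_\beta\in\mathbb C$ and $a_\beta,b_\beta\in\R$, with $|a_\beta|,|b_\beta|\le e_\beta$ and $\sum e_\beta|m_\beta|<\infty$. If $z=\sum a_\beta m_\beta$ and $\sum b_\beta m_\beta=\pm iz$, then
\[
|z|^2\le2\sum_{\beta,\gamma}e_\beta e_\gamma\big(|m_\beta||m_\gamma|-\Re (m_\beta\overline{m_\gamma})\big).
\]
\end{lemma}

\begin{proof}
Multiplying all $m_\beta$ by one unimodular constant, we may assume that $\sum e_\beta m_\beta\ge0$. Since $a_\beta$ and $b_\beta$ are real,
\[
|z|^2=(\Im z)^2+(\Im iz)^2\le2\Big(\sum e_\beta|\Im m_\beta|\Big)^2 .
\]
The triangle inequality for the vectors $e_\beta(\Re m_\beta,|\Im m_\beta|)$ gives
\[
\Big(\sum e_\beta|\Im m_\beta|\Big)^2\le\Big(\sum e_\beta|m_\beta|\Big)^2-\Big|\sum e_\beta m_\beta\Big|^2 .
\]
Expanding the right side finishes the proof.
\end{proof}

\section{The conjugate operator and Cauchy--Riemann relations}

\begin{lemma}\label{match}
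The set $\Lambda$ can be partitioned into pairs $(\lambda,\lambda')$ whose levels $k,k'$ satisfy $|k-k'|\le J$ and whose centres satisfy $d(x_\lambda,x_{\lambda'})\le J\delta^k$. Here $J$ is an integer depending only on $A$ and $\delta$.
\end{lemma}

\begin{proof}
Join $(k,y)$ and $(k',y')$ by an edge if $|k-k'|\le J_1$ and $d(y,y')\le J_1\delta^{\min(k,k')}$. This makes $\Lambda$ an infinite, locally finite graph. We show that it is connected when $J_1$ is large.

Let $(k,y)\in\Lambda$. There is $z\in X_k$ with $0<d(y,z)<2\delta^k$. Call the index terminal if $B(y,5A\delta^k)=X$. If it is not terminal, \eqref{gap} gives a point $w$ with $5\delta^k\le d(y,w)<5A\delta^k$. Choose $z'\in X_k$ with $d(w,z')<2\delta^k$. Then $0<d(z,z')<(5A+4)\delta^k$. If $\delta^{-J_0}>5A+4$, the points $z,z'$ cannot both belong to $X_{k-J_0}$. Hence one of them is the centre of an index of level between $k-J_0$ and $k-1$. We call that index the parent of $(k,y)$.

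An ancestor of level $l$ has its centre within $C\delta^l$ of $y$. If $X$ is unbounded, no index is terminal, so for large $J_1$ any two indices have equal or adjacent ancestors. If $X$ is bounded, every chain of parents ends at a terminal index. Terminal indices satisfy $\delta^{k+1}\le\diam X\le10A\delta^k$, so for large $J_1$ they are mutually adjacent. Thus the graph is connected.

The vertices of a finite rooted tree of even order can be paired at distance at most two. Indeed, remove a deepest leaf together with a sibling, or with its parent if it has no sibling, and use induction. Exhaust $\Lambda$ by finite connected sets of even order and pair each of them along a spanning tree. Every vertex has finitely many possible partners, so a diagonal argument gives a pairing of $\Lambda$ at graph distance at most two.
\end{proof}

Order each pair and define
\[
\cH\psi_\lambda=\psi_{\lambda'},\qquad \cH\psi_{\lambda'}=-\psi_\lambda .
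\]
Then $\cH$ is real and unitary, $\cH^*=-\cH$, and $\cH^2=-I$.

Let us check \eqref{CZ}. The kernel of $\cH$ is $\sum_kK_k$, where $K_k$ collects the terms $\psi_{\lambda'}(x)\psi_\lambda(y)-\psi_\lambda(x)\psi_{\lambda'}(y)$ with $\lambda$ of level $k$. By \eqref{wav} and Lemma \ref{match}, $K_k$ obeys the bound in \eqref{proj}. For $d(y,y')\le d(x,y)/2$, the difference $K_k(x,y)-K_k(x,y')$ obeys it with the extra factor $(d(y,y')/\delta^k)^\eta$. The terms with $\delta^k\le d(x,y)$ are summed using the exponential factor and doubling. The terms with $\delta^{k+1}>\diam X$ vanish. For the remaining ones, let $r>d(x,y)$ and $B(x,2Ar)\ne X$. By \eqref{gap}, the set $B(x,3Ar)\setminus B(x,r)$ contains a ball of radius $r$, so $V(x,3Ar)\ge(1+c)V(x,r)$. These terms therefore decrease geometrically, and \eqref{CZ} follows.

If $\tau=\cH\sigma$, then $\tau_\lambda=-\sigma_{\lambda'}$ and $\tau_{\lambda'}=\sigma_\lambda$. Hence $F=\sigma\pm i\tau$ satisfies
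\begin{equation}\label{CR}
F_{\lambda'}=\pm iF_\lambda\qquad\text{for every pair }(\lambda,\lambda').
\end{equation}
These relations replace the Cauchy--Riemann equations.

\begin{proposition}\label{interpol}
If a complex measure $F$ satisfies \eqref{CR}, then
\[
\|SF\|_1\le C\,\|\cN F\|_1^{1/2}\,\|F\|^{1/2}.
\]
\end{proposition}

\begin{proof}
Put $m^n_\beta=\int s^n_\beta\,dF$ and $A_n=\sum_{\beta\in X_n}|m^n_\beta|\le\|F\|$. For $l\le n$ and $\alpha\in X_l$, formula \eqref{interp} gives $m^l_\alpha=\sum_\beta s^l_\alpha(\beta)m^n_\beta$. The defects
\[
G^{l,n}_\alpha=\sum_{\beta\in X_n}s^l_\alpha(\beta)|m^n_\beta|-|m^l_\alpha|
\]
are nonnegative, and $\sum_\alpha G^{l,n}_\alpha=A_n-A_l$ by \eqref{spl}. Telescoping, we obtain
\begin{equation}\label{tele}
\sum_{n\in\Z}\ \sum_{\alpha\in X_{n-i}}G^{n-i,n}_\alpha\le i\,\|F\|\qquad(i\ge1).
\end{equation}

Fix an index $\lambda$ of level $k$, which may be either member of its pair, and let $n=k+J+1$. Both wavelets of the pair belong to $\cV_n$, and their values at $\beta\in X_n$ are bounded by
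\[
e_\beta=C\,V_\lambda^{-1/2}e^{-cd(\beta,x_\lambda)/\delta^k}.
\]
By \eqref{interp} and \eqref{CR}, Lemma \ref{key} applies with $z=F_\lambda$ and $m_\beta=m^n_\beta$. For $j\ge0$ let $B_j=B(x_\lambda,\delta^{k-j})$ and
\[
M_{\lambda,j}=\sum_{\beta\in X_n\cap B_j}|m^n_\beta|,\qquad
D_{\lambda,j}=M_{\lambda,j}-\Big|\sum_{\beta\in X_n\cap B_j}m^n_\beta\Big| .
\]
The terms $|m_\beta||m_\gamma|-\Re(m_\beta\overline{m_\gamma})$ are nonnegative, and their sum over $\beta,\gamma\in X_n\cap B_j$ is at most $2M_{\lambda,j}D_{\lambda,j}$. Grouping the pairs $\beta,\gamma$ by the first $B_j$ which contains both, we get
\begin{equation}\label{coef}
|F_\lambda|^2\le C\,V_\lambda^{-1}\sum_{j\ge0}e^{-c\delta^{-j}}M_{\lambda,j}D_{\lambda,j}.
\end{equation}

We estimate the two factors separately. Below, $Q$ denotes a sufficiently large structural constant. Let $x\in B_\lambda$. By \eqref{spl}, each spline $s^n_\beta$ with $\beta\in B_j$ is at most $C\delta^{-j\eta}V(x,\delta^{k-j})$ times a test function for $\cN F(x)$. By doubling, the number of these splines and the ratio $V(x,\delta^{k-j})/V_\lambda$ grow at most like powers of $\delta^{-j}$. Therefore
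\begin{equation}\label{Mest}
M_{\lambda,j}\le C\delta^{-jQ}\,V_\lambda\,\cN F(x)\qquad(x\in B_\lambda).
\end{equation}

Next let $l=k-j-j_0$. A bounded number of splines of level $l$ are nonzero at $x_\lambda$, so one of them satisfies $s^l_\alpha(x_\lambda)\ge2c_0$, with a structural $c_0>0$. If the fixed integer $j_0$ is large enough, H\"older continuity gives $s^l_\alpha\ge c_0\one_{B_j}$. By the triangle inequality, $\sum w_\beta|m_\beta|-|\sum w_\beta m_\beta|$ is a nondecreasing function of the weights $w_\beta\ge0$. Hence $c_0D_{\lambda,j}\le G^{l,n}_\alpha$. For given $k$ and $j$, each $\alpha$ is selected by at most $C\delta^{-jQ}$ indices $\lambda$, because their centres are $\delta^{k+1}$-separated points of $B(\alpha,C\delta^l)$. So \eqref{tele} yields
\begin{equation}\label{Dest}
\sum_{\lambda\in\Lambda}D_{\lambda,j}\le C(j+1)\,\delta^{-jQ}\|F\| .
\end{equation}

Set $t_\lambda=\sum_je^{-c\delta^{-j}}\delta^{-jQ}D_{\lambda,j}$. Then $\sum t_\lambda\le C\|F\|$ by \eqref{Dest}, while \eqref{coef} and \eqref{Mest} give
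\[
(SF)^2\le C\,\cN F\,\sum_\lambda t_\lambda V_\lambda^{-1}\one_{B_\lambda}.
\]
The proposition follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{secA}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $F$ be a complex measure satisfying \eqref{CR}. We claim that it has a density in $H^1$, of norm at most $C\|F\|$.

Let $\Lambda_N$ be the union of the pairs which have a member of level between $-N$ and $N$, and put $F^N=\sum_{\lambda\in\Lambda_N}F_\lambda\psi_\lambda$. By \eqref{wav}, the sum of $V_\lambda^{1/2}|F_\lambda|$ over any one level is at most $C\|F\|$. Hence \eqref{norms} applies to $F^N$, and $\|SF^N\|_1<\infty$. Moreover, $F^N$ differs from $\Pi_{N+1}F-\Pi_{-N}F$ only by terms from $2J$ levels. By \eqref{proj}, $\|F^N\|_1\le C\|F\|$ uniformly in $N$.

The function $F^N$ also satisfies \eqref{CR}. Proposition \ref{interpol} and \eqref{norms} give
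\[
\|SF^N\|_1\le C\|SF^N\|_1^{1/2}\|F\|^{1/2}.
\]
Dividing and letting $N\to\infty$, we obtain $\|SF\|_1\le C\|F\|$. By \eqref{norms} and dominated convergence, $F^N$ converges in $H^1$ to a function $g$ with $\|g\|_{H^1}\le C\|F\|$.

All wavelet coefficients of $\nu=F-g\mu$ vanish, so $\Pi_k\nu$ does not depend on $k$. If $\mu(X)=\infty$, it tends to zero as $k\to-\infty$ by \eqref{proj}. If $\mu(X)<\infty$, then for very negative $k$ it equals $\nu(X)/\mu(X)=0$. Thus $\nu$ annihilates all splines. Every bounded Lipschitz function $\varphi$ is the uniform limit of $\sum_\alpha\varphi(\alpha)s^k_\alpha$ as $k\to\infty$, so $\nu=0$. The claim is proved.

Applying the claim to $\sigma\pm i\cH\sigma$ gives (b), the sufficiency in (a), and the first inequality in \eqref{main}. The rest of (a) is the boundedness of $\cH$ from $H^1$ to $L^1$. Finally, by \eqref{main}, the map $f\mapsto(f,\cH f)$ embeds $H^1$ isomorphically in $L^1\times L^1$. Its transpose $(b_0,b_1)\mapsto b_0-\cH b_1$ therefore maps $L^\infty\times L^\infty$ onto BMO, which is (c).
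\end{proof}

\section{A branched surface}\label{secM}

The rest of the paper is independent of Sections \ref{secW}--\ref{secA}. Let $\T=\R/\Z$, and let $G$ be the group of finitely supported sequences $\omega=(\omega_0,\omega_1,\dots)$ in $\Z_2$, with standard generators $e_j$. Write $G_n$ for the subgroup generated by $e_0,\dots,e_{n-1}$. The \emph{level} $\ell(a)$ of an integer $a\ne0$ is the number $j$ such that $a$ is an odd multiple of $2^j$. We put $\ell(0)=0$.

Take one cylinder $\R\times\T$, with coordinates $(x,y)$, for each $\omega\in G$. We call these cylinders sheets. Cut every sheet along the slits $\{a\}\times[0,\frac12]$, $a\in\Z$. Glue the left bank of the slit at $a$ in the sheet $\omega$ to the right bank of the same slit in the sheet $\omega+e_{\ell(a)}$. The result is a connected Riemann surface $M$. It covers the cylinder, with branching of order two over the endpoints of the slits.

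Choose a function $\rho$ on the cylinder which is $1$-periodic in $x$ and is smooth and positive away from these endpoints. Near each endpoint $z_0$ let it equal $c/|z-z_0|$, where $z=x+iy$. Normalize it by $\int_0^1\int_\T\rho\,dy\,dx=1$. Give $M$ the metric $\rho\,|dz|^2$. In the coordinate $w=\sqrt{z-z_0}$ this is $4c\,|dw|^2$, so the metric is smooth.

The part of $M$ over $|x-a|\le\frac12$ splits into \emph{cells}, each formed by two sheets. All cells, with their collars, are isometric to one compact connected surface with boundary. Hence $M$ is complete and has bounded geometry. The maps $\sigma_j:\omega\mapsto\omega+e_j$ are isometries.

On each sheet $d\mu=\rho\,dx\,dy$. The function $\rho$ is bounded below and belongs to $L^{3/2}_{\rm loc}$. The Dirichlet integral is conformally invariant, so it can be computed in the flat coordinates. Put
\[
\Omega_n=\{(x,y,\omega):0<x<2^n,\ \omega\in G_n\}.
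\]
This is a connected component of $\{0<x<2^n\}$, with $\mu(\Omega_n)=4^n$ and $\diam\Omega_n\le C2^n$ (see \eqref{flip}).

For $j\ge1$ call the intervals $2^j(4l+1,4l+3)$, $l\in\Z$, \emph{active}. Their endpoints have level $j$, their midpoints have level $j+1$, and all other integers in them have level less than $j$. Let $r_j(\omega)=(-1)^{\omega_j}$. The next lemma says that, on functions odd under $\sigma_j$, the slits of level $j$ act like a Dirichlet boundary condition.

\begin{lemma}\label{quasi}
Let $j,m\ge1$, $n\ge j+2$, $\kappa=\pi m2^{-j-1}$ and $0\le\theta\le1$. Let $E(x)=\sin\kappa(x-a)$ on each active interval $(a,a+2^{j+1})$, and $E=0$ elsewhere. Suppose that $P(x,\omega)$ is real, Lipschitz in $x$ and independent of $\omega_0,\dots,\omega_{j+1}$, with $|P|\le1$ and $|\partial_xP|\le\theta\kappa$. Then $\phi=P\,r_jE\,\one_{\Omega_n}$ is Lipschitz on $M$, and
\[
\|\sqrt\Delta\,\phi-\kappa\phi\|_2\le C\kappa\,(\theta+2^{-j/2}+\kappa)\,\mu(\Omega_n)^{1/2}.
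\]
\end{lemma}

\begin{proof}
The function $\phi$ has equal values on sheets glued inside an active interval, and it vanishes on all other slits. So it is Lipschitz. For real $v\in C_c^\infty(M)$ put
\[
\Gamma(v)=\mu(\Omega_n)^{1/2}\big(\|\nabla v\|_2+\kappa\|v\|_2\big).
\]
Integrals in $dx\,dy$ below are taken over $\Omega_n$. We have
\[
\int\nabla\phi\cdot\nabla v\,d\mu=\int P\,r_jE'\,\partial_xv\,dx\,dy+O(\theta\kappa\,\Gamma(v)).
\]
Integrate by parts along the lifts to $M$ of the horizontal segments over each active interval. The coefficient $P\,r_jE'$ is Lipschitz along these lifts. The interior terms give $\kappa^2\int\phi v\,dx\,dy+O(\theta\kappa\,\Gamma(v))$.

At an endpoint $a$, the sheets $\omega$ and $\omega+e_j$ belong to the same cell and carry opposite values of $P\,r_jE'$. Their joint boundary term is at most
\[
\kappa\,\Big|\int_\T\big(v(a\pm,y,\omega)-v(a\pm,y,\omega+e_j)\big)\,dy\Big|
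\le C\kappa\,\|\nabla v\|_{L^2(\text{cell})}.
\]
To see the inequality, move both circles to the boundary of the cell by integrating $\partial_xv$, and apply the trace and Poincar\'e inequalities on the cell. At most $C2^{-j}\mu(\Omega_n)$ cells occur, each of them once. Hence the boundary terms add up to $O(\kappa2^{-j/2}\Gamma(v))$.

It remains to replace $dx\,dy$ by $d\mu$. The set $\Omega_n$ consists of $\mu(\Omega_n)$ flat cylinders of length one. On each of them $1-\rho$ has mean zero and a fixed $L^{3/2}$ norm. The Sobolev--Poincar\'e inequality gives
\[
\Big|\int\phi v\,(1-\rho)\,dx\,dy\Big|\le C\mu(\Omega_n)^{1/2}\|\nabla(\phi v)\|_2\le C\,\Gamma(v).
\]
Altogether,
\[
\big|\langle(\sqrt\Delta-\kappa)\phi,(\sqrt\Delta+\kappa)v\rangle\big|
=\Big|\int(\nabla\phi\cdot\nabla v-\kappa^2\phi v)\,d\mu\Big|
\le C\kappa(\theta+2^{-j/2}+\kappa)\,\Gamma(v).
\]
Since $M$ is complete, this extends to all real $v$ in the domain of $\sqrt\Delta$. Take $v=(\sqrt\Delta+\kappa)^{-1}(\sqrt\Delta-\kappa)\phi$. Then $\|\nabla v\|_2+\kappa\|v\|_2\le2\|(\sqrt\Delta-\kappa)\phi\|_2$, and the lemma follows.
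\end{proof}

\section{Almost self-conjugate functions}

On the line a real function is orthogonal to its Hilbert transform. On an interval with Dirichlet conditions the two can almost coincide.

\begin{lemma}\label{trig}
For every $\varepsilon>0$ there are real numbers $a_1,\dots,a_K$ such that $\mathsf s(t)=\sum a_m\sin\pi mt$ and $\mathsf c(t)=\sum a_m\cos\pi mt$ satisfy
\[
\int_0^1\mathsf s^2\,dt=1,\qquad\int_0^1(\mathsf s-\mathsf c)^2\,dt\le\varepsilon .
\]
\end{lemma}

\begin{proof}
First take $a_m=m^{-1/2}$, and let $H_K=\sum_{m\le K}1/m$. Then $\int_0^1\mathsf s^2=\int_0^1\mathsf c^2=H_K/2$. Since $2\mathsf s\mathsf c=\Im\big((\sum a_me^{i\pi mt})^2\big)$,
\[
2\int_0^1\mathsf s\mathsf c\,dt=\frac2\pi\sum_{\substack{m,l\le K\\ m+l\text{ odd}}}\frac1{\sqrt{ml}\,(m+l)} .
\]
For fixed $m$, comparison with an integral gives
\[
\sum_{\substack{l\le K\\ m+l\text{ odd}}}\frac1{\sqrt l\,(m+l)}
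\ge\frac12\int_2^K\frac{dt}{\sqrt t\,(m+t)}
\ge\frac\pi{2\sqrt m}-\frac{\sqrt2}m-\frac1{\sqrt K}.
\]
Thus $2\int_0^1\mathsf s\mathsf c\ge H_K-C$, and so $\int_0^1(\mathsf s-\mathsf c)^2\le C$. Divide the coefficients by $\sqrt{H_K/2}$ and take $K$ large.
\end{proof}

Given such polynomials, define $4$-periodic functions $\mathsf S,\mathsf C,\Phi$ which vanish on $[-1,1]$ and for $1<t<3$ are given by
\[
\mathsf S(t)=\mathsf s\Big(\frac{t-1}2\Big),\qquad
\mathsf C(t)=\mathsf c\Big(\frac{t-1}2\Big),\qquad
\Phi(t)=\sum_m\frac{2a_m}{\pi m}\sin\frac{\pi m(t-1)}2 .
\]
The functions $\mathsf S$ and $\Phi$ are Lipschitz, and $\Phi'=\mathsf C$. Let $t_i$ be uniform on $\R/4\Z$ and let $\epsilon_i$ be random signs, all independent. For $\gamma>0$ put
\begin{equation}\label{model}
P_0=1,\qquad P_i=P_{i-1}\big(1+\gamma\epsilon_i\mathsf S(t_i)\big),\qquad
Z_N=\gamma\sum_{i=1}^NP_{i-1}\,\epsilon_i\mathsf C(t_i).
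\end{equation}

\begin{lemma}\label{product}
For every $\tau\in(0,1)$ one can choose the polynomials, $N$ and $\gamma$ so that
\[
0<P_i\le2^i\quad(i\le N),\qquad \E\sqrt{P_N}\le\tau,\qquad\E|Z_N|\le3 .
\]
\end{lemma}

\begin{proof}
Choose $T$ with $e^{-T/16}\le\tau$. Apply Lemma \ref{trig} with $\varepsilon=T^{-1}e^{-T/2}$. Then take $N$ so large that $\gamma=\sqrt{T/N}$ satisfies $\gamma\|\mathsf S\|_\infty\le\frac12$. This gives the first assertion.

We have $\E\,\mathsf S(t_i)^2=\frac12$, and $\frac12(\sqrt{1+a}+\sqrt{1-a})\le1-a^2/8$ for $|a|\le1$. Hence $\E\sqrt{P_N}\le(1-\gamma^2/16)^N\le\tau$. Also $\E P_i^2=(1+\gamma^2/2)^i\le e^{T/2}$. The terms of
\[
Z_N-(P_N-1)=\gamma\sum_{i=1}^NP_{i-1}\,\epsilon_i(\mathsf C-\mathsf S)(t_i)
\]
are orthogonal, so its second moment is at most $Te^{T/2}\varepsilon=1$. Finally, $\E P_N=1$ implies $\E|P_N-1|\le2$.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{secB}

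\begin{proof}[Proof of Theorem \ref{thmB}\textup{(c)}]
Fix $0<\tau\le1/16$ and the data of Lemma \ref{product}. For a large integer $L$ put
\[
j_i=(N+1-i)L\quad(1\le i\le N),\qquad n=(N+1)L,\qquad\Omega=\Omega_n .
\]
The symbols $o$ and $O$ refer to $L\to\infty$ with these data fixed. The constants $C$ do not depend on $\tau$ or on the data.

Define $P_i$ and $Z_N$ on $\Omega$ by \eqref{model}, with $t_i=2^{-j_i}x$ and $\epsilon_i=r_{j_i}(\omega)$. Under the normalized volume on $\Omega$, the signs $\epsilon_i$ and the binary digits of $\lfloor x\rfloor$ are independent and uniform. Up to an error $2^{2-L}$, the number $t_i$ modulo $4$ is determined by the digits in positions $j_i-L+2,\dots,j_i+1$. These blocks are disjoint, so the joint law of the $t_i$ and $\epsilon_i$ converges to that used in Lemma \ref{product}. The functions in \eqref{model} are bounded and almost everywhere continuous. Hence, for large $L$,
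\begin{equation}\label{moments}
\int_\Omega P_N\,d\mu=\mu(\Omega),\qquad
\int_\Omega\sqrt{P_N}\,d\mu\le2\tau\mu(\Omega),\qquad
\int_\Omega|Z_N|\,d\mu\le4\mu(\Omega).
\end{equation}
The first identity is exact, by averaging over the signs. Set
\[
u=\gamma\,\one_\Omega\sum_{i=1}^NP_{i-1}\,r_{j_i}\,2^{j_i}\Phi(2^{-j_i}x),\qquad f=\sqrt\Delta\,u .
\]

\smallskip
\emph{The norms of $f$ and $\cR f$.}
The function $P_{i-1}$ does not depend on $\omega_0,\dots,\omega_{j_i+1}$, and $\partial_xP_{i-1}=O(2^{-L}2^{-j_i})$. On an active interval with left endpoint $a$,
\[
2^j\Phi(2^{-j}x)=\sum_ma_m\kappa_m^{-1}\sin\kappa_m(x-a),\qquad\kappa_m=\pi m2^{-j-1}.
\]
We may therefore apply Lemma \ref{quasi} to each of the finitely many pairs $(i,m)$, with $P=2^{-N}P_{i-1}$. It shows that $u$ is Lipschitz with compact support and that
\begin{equation}\label{fform}
f=\gamma\,\one_\Omega\sum_{i=1}^NP_{i-1}\,r_{j_i}\mathsf S(2^{-j_i}x)+g=(P_N-1)\one_\Omega+g,
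\qquad\|g\|_2=o(\mu(\Omega)^{1/2}).
\end{equation}
Moreover, $\cR f=\nabla u$, and $\partial_xu=Z_N+O(2^{-L})$ on $\Omega$. Since $|\nabla u|=\rho^{-1/2}|\partial_xu|$, we obtain $\|\cR f\|_1\le C\mu(\Omega)$ from \eqref{moments}.

To control $f$ far from $\Omega$ we use
\begin{equation}\label{sqrt}
f=\frac1{2\sqrt\pi}\int_0^\infty(u-e^{-t\Delta}u)\,t^{-3/2}\,dt .
\end{equation}
By \eqref{heat}, $|f(p)|\le C\|u\|_1\,d(p,\Omega)^{-3}$ outside $\overline\Omega$. The integral of $|f|$ over $\{d(p,\Omega)>2^n\}$ is therefore at most $C2^{-n}\|u\|_1=O(2^{-L})\mu(\Omega)$. The complementary set has measure at most $C\mu(\Omega)$. Hence $\|g\|_1=o(\mu(\Omega))$, and for large $L$
\begin{equation}\label{upper}
\|f\|_1+\|\cR f\|_1\le C\mu(\Omega).
\end{equation}
The truncations of the integral \eqref{sqrt} have mean zero, because $M$ is stochastically complete. They converge in $L^2$ and obey the same decay bound. Thus $\int f\,d\mu=0$, so $f$ is a multiple of a molecule and belongs to $H^1\cap L^2$.

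\smallskip
\emph{The Hardy norm of $f$.}
Let $U=\{p\in\Omega:P_N(p)>1/\tau\}$. By \eqref{moments},
\[
\mu(U)\le\tau\mu(\Omega),\qquad
\int_UP_N\,d\mu\ge\mu(\Omega)-\tau^{-1/2}\int_\Omega\sqrt{P_N}\,d\mu\ge\tfrac12\mu(\Omega).
\]
Let $\mathcal M$ be the Hardy--Littlewood maximal operator, and put $b=\log^+(\tau^{-1}\mathcal M\one_U)$. The theorem of Coifman and Rochberg \cite{CR}, which holds for doubling measures, gives $\|b\|_{\BMO}\le C$. We have $0\le b\le\log(1/\tau)$, with equality on the right almost everywhere on $U$. The weak type $(1,1)$ of $\mathcal M$ gives $\mu\{b>t\}\le Ce^{-t}\mu(\Omega)$, so $\|b\|_1\le C\mu(\Omega)$. By \eqref{fform},
\begin{equation}\label{lower}
C\|f\|_{H^1}\ge\int fb\,d\mu\ge\Big(\frac12\log\frac1\tau-C-o(1)\Big)\mu(\Omega).
\end{equation}

Since $\tau$ is arbitrary, \eqref{upper} and \eqref{lower} show that the first inequality in \eqref{riesz} fails on $H^1\cap L^2$. The bounded map $f\mapsto(f,\cR f)$ from $H^1$ to $L^1\times L^1$ is thus not bounded below, and its transpose is not onto. This means that $\BMO\ne L^\infty+\cR^*L^\infty$.

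Finally, let $Y$ be the closure in $L^1\times L^1$ of the pairs $(f,\cR f)$ with $f\in H^1\cap L^2$. By the weak type inequality, every element of $Y$ is again of the form $(f,\cR f)$. If all its first components belonged to $H^1$, the closed graph theorem would give the inequality just disproved. So one of them lies in $L^1\setminus H^1$.
\end{proof}

\section{Appendix}

We verify the geometric and heat kernel estimates on $M$. The lines $y=\frac34$ avoid the slits. One can travel along such a line to the nearest slit of level $j$, change sheets inside a cell, and return. Thus
\begin{equation}\label{flip}
d(p,\sigma_jp)\le C2^j\qquad(p\in M).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmB}\textup{(a)}]
For bounded radii the assertions follow from bounded geometry. Let $I$ be an interval with half-integer endpoints and $2^m\le|I|<2^{m+1}$. Let $G_I$ be the group generated by the $e_{\ell(a)}$, $a\in I\cap\Z$. Each component of $\{x\in I\}$ consists of the sheets from one coset of $G_I$. We call it a box.

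All levels less than $m$ occur in $I$, and at most two other levels do. Hence $2^m\le|G_I|\le2^{m+2}$. A box therefore has volume comparable to $|I|^2$, and diameter at most $C|I|$ by the argument for \eqref{flip}. Since $|\nabla x|\le C$, a ball of large radius $r$ contains a box and is contained in a box, both with $|I|\asymp r$. Thus $V(p,r)\asymp r^2$.

Let $W$ be a box over $I$, let $u$ be smooth, and put $D=\int_W|\nabla u|\,d\mu$. Denote by $u_{a,\omega}$ the mean of $u$ over the cell at $a$ containing the sheet $\omega$. The Poincar\'e and trace inequalities on a cell give
\begin{equation}\label{cells}
\sum_{\text{cells}}\int_{\text{cell}}|u-u_{\text{cell}}|\,d\mu+\sum_{a,\omega}|u_{a+1,\omega}-u_{a,\omega}|\le CD ,
\end{equation}
where all sums are restricted to $W$. If $\ell(a)=j$, then $u_{a,\omega}=u_{a,\omega+e_j}$. For each level $j$ occurring in $I$, every point of $I$ is within $R_j=\min(2^{j+1},|I|)$ of a slit of that level in $I$. Summing differences from the nearest such slit, we get
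\[
\sum_{a,\omega}|u_{a,\omega}-u_{a,\omega+e_j}|\le CR_jD .
\]
Since $\sum_jR_j\le C|I|$, it follows that $\sum_{a,\omega}|u_{a,\omega}-u_{a,\omega+\omega'}|\le C|I|D$ for every $\omega'\in G_I$. Averaging over $\omega'$, we may replace $u_{a,\omega}$ by its mean over $\omega$ at the cost $C|I|D$. This mean depends on $a$ alone. The discrete Poincar\'e inequality on $I$ and \eqref{cells} then give $\int_W|u-u_W|\,d\mu\le C|I|D$.

This proves \eqref{poincare} with a fixed dilate of $B$ on the right. On a doubling geodesic space the dilation can be removed, and the $L^2$ Poincar\'e inequality follows as well \cite{HK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}\textup{(b)}]
Doubling and the $L^2$ Poincar\'e inequality imply the two-sided Gaussian bounds, stochastic completeness, and the Harnack inequality \cite{SC}. By the resulting decay of oscillations, there is $C_1$ such that for $v$ harmonic in $B(q,C_1R)$,
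\begin{equation}\label{odd}
|v(q)|\le\tfrac12\sup_{B(q,C_1R)}|v|\qquad\text{if } v(q')=-v(q)\text{ for some }q'\in B(q,R).
\end{equation}
In this setting, by \cite{CJKS}, the gradient bound in \eqref{heat} follows from the estimate
\begin{equation}\label{grad}
|\nabla u(p)|\le C/r\qquad\text{for $u$ harmonic in $B(p,r)$ with $|u|\le1$}.
\end{equation}

We first prove a special case. Suppose that $v$ is harmonic and invariant under $G_j$ in $B(p,C_22^j)$, where $C_2$ is a large constant, and that $|v|\le1$. We claim that
\begin{equation}\label{inv}
|\nabla v(p)|\le C2^{-j}.
\end{equation}
By bounded geometry we may assume that $j$ is large. If no slit of level at least $j$ lies within $2^{j-2}$ of $x(p)$, then $v$ descends to a bounded harmonic function on a flat cylinder of length $2^{j-1}$. Lifting it to the plane gives \eqref{inv}.

Otherwise let $a$ be the position of such a slit. It is the only one in $|x-a|<2^{j-1}$. On the component of this set containing $p$, write $v=v_++v_-$, with $v_+$ even and $v_-$ odd under $\sigma_{\ell(a)}$. The function $v_+$ descends to a cylinder and is treated as before. The function $v_-$ descends to flat cylinders on either side of $a$. Let $\alpha$ be the supremum of $|v_-|$ over $|x-a|\le1$. The maximum principle gives
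\[
|v_-|\le\alpha+2^{2-j}|x-a| .
\]
Over $|x-a|\le1$ the map $\sigma_{\ell(a)}$ moves points a bounded distance, so \eqref{odd} gives $\alpha\le\frac12(\alpha+C2^{-j})$. Hence $|v_-|\le C2^{-j}(1+|x-a|)$. If $|x(p)-a|\ge1$, apply the planar gradient estimate on a disc of radius $|x(p)-a|$. If not, use the local gradient estimate on $M$. This proves \eqref{inv}.

Now let $u$ be as in \eqref{grad}, with $r$ large. Choose $m$ so that $2^m$ is comparable to a small fixed multiple of $r$. Let $u_j$ be the average of $u$ over $G_j$, and put $v_j=u_j-u_{j+1}$. By \eqref{flip}, $u_m$ and the $v_j$, $j<m$, are harmonic and bounded by $1$ in $B(p,r/2)$. The function $v_j$ is invariant under $G_j$ and odd under $\sigma_j$. Iterating \eqref{odd} with $R=C2^j$, we find $|v_j|\le Ce^{-cr2^{-j}}$ in $B(p,r/4)$. Since $u=u_m+\sum_{j<m}v_j$, estimate \eqref{inv} yields
\[
|\nabla u(p)|\le C2^{-m}+C\sum_{j<m}2^{-j}e^{-cr2^{-j}}\le C/r .
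\]
This proves \eqref{grad}, and hence \eqref{heat}.

Doubling and \eqref{heat} imply that $\cR$ is bounded on $L^s$ for $1<s<\infty$ \cite{ACDH} and is of weak type $(1,1)$ \cite{CD}. Doubling and the Poincar\'e inequality imply that it is bounded from $H^1$ to $L^1$ \cite{R}.
\end{proof}

\end{document}
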